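\documentclass[11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
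\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\geo}{geo}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\H}{\mathbb H}
\newcommand{\FF}{\mathcal F}

\begin{document}

\title[Lyapunov exponents and the volume of representations]
{Lyapunov exponents and the volume of $\SL(n,\C)$-representations of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a hyperbolic $3$-manifold of finite volume and let $\rho$ be a
boundary-unipotent representation of $\pi_1(M)$ in $\SL(n,\C)$ or $\PGL(n,\C)$.
We prove that $|\Vol(\rho)|\le\Vol(M)\sum_{i<j}(\lambda_i-\lambda_j)$, where
$\lambda_1\ge\dots\ge\lambda_n$ are the Lyapunov exponents of $\rho$ along the
geodesic flow. Unless both sides vanish, equality holds only for the geometric
representation and its complex conjugate. The inequality comes from exact
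formulas which express the volume and all the exponents as integrals against one
measure on a bundle of flags. As consequences, we bound the volume by the
eigenvalues of closed geodesics, and the Borel regulator of a representation over
a number field by their heights. For closed manifolds, we extend the inequality to
metrics with a lower Ricci bound and to all complex simple Lie groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec.intro}

Let $M$ be a closed, oriented $3$-manifold and $\rho$ a representation of
$\pi_1(M)$ in $\SL(n,\C)$. Choose a Hermitian metric on the associated flat
bundle, and let $\varphi$ be the self-adjoint part of the flat connection. The
\emph{volume} of $\rho$ is the number
\begin{equation}\label{eq.voldef}
\Vol(\rho)=\frac{2i}{3}\int_M\Tr(\varphi\wedge\varphi\wedge\varphi).
\end{equation}
It is the imaginary part of the Cheeger-Chern-Simons invariant. Garoufalidis,
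Thurston and Zickert \cite{GTZ} extended this invariant to manifolds with boundary
and to \emph{boundary-unipotent} representations, those which send every
peripheral subgroup into a conjugate of the group $N$ of unipotent upper
triangular matrices. They gave an algorithm for it, and found many different
volumes already for $n=3$ and $n=4$ on the simplest knot complements.

One of these volumes is well understood. Suppose that $M$ is hyperbolic with
holonomy $\rho_{\geo}$, and let $\phi_n\colon\PSL(2,\C)\to\PGL(n,\C)$ be the
irreducible representation. Then $\phi_n\circ\rho_{\geo}$ has volume
$\binom{n+1}{3}\Vol(M)$ \cite{GTZ}. Bucher, Burger and Iozzi
\cite[Theorem~1]{BBI} proved that every $\rho$ satisfies
\begin{equation}\label{eq.BBI}
|\Vol(\rho)|\le\binom{n+1}{3}\Vol(M),
\end{equation}
with equality only if $\rho$ is conjugate to $\phi_n\circ\rho_{\geo}$ or to its
complex conjugate. The right side of \eqref{eq.BBI} is the same for all
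representations of rank $n$. It therefore does not say what the other volumes
measure about the representations that produce them.

We show that volume forces growth. The volume of $\rho$ is bounded by the rate at
which the monodromy grows along a typical geodesic of $M$, with the best possible
constant. The number $\binom{n+1}{3}=\sum_{i<j}(j-i)$ in \eqref{eq.BBI} turns out
to be this growth rate for the geometric representation.

\subsection{Statement of our results}\label{sub.results}

Let $M=\Gamma\backslash\H^3$ be an oriented hyperbolic $3$-manifold of finite
volume, and let $\rho\colon\Gamma\to\PGL(n,\C)$ be boundary-unipotent. The
condition is empty when $M$ is closed. Representations in $\SL(n,\C)$ and
$\SL(n,\C)/\langle\pm I\rangle$ are included by projecting them. We represent
elements of $\PGL(n,\C)$ by matrices with $|\det|=1$.

\begin{definition}\label{def.lyap}
Fix $o\in\H^3$. Almost every geodesic ray $x(T)$ comes within a bounded distance of
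points $\gamma_ko$, $\gamma_k\in\Gamma$, at some times $T_k\to\infty$. The
\emph{Lyapunov exponents} $\lambda_1\ge\dots\ge\lambda_n$ of $\rho$ are the limits
of $\frac1{T_k}\log$ of the singular values of $\rho(\gamma_k)$. We put
\begin{equation}\label{eq.L}
L(\rho)=\sum_{i<j}(\lambda_i-\lambda_j).
\end{equation}
\end{definition}

The limits exist and are the same for almost all rays; see
Section~\ref{sec.lyap}. The exponents of $\phi_n\circ\rho_{\geo}$ are
$\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2$.

\begin{theorem}[Proof in Section~\ref{sec.proof}]\label{thm.main}
Every boundary-unipotent representation $\rho\colon\Gamma\to\PGL(n,\C)$ satisfies
\begin{equation}\label{eq.main}
|\Vol(\rho)|\le L(\rho)\Vol(M).
\end{equation}
Equality holds if and only if all exponents vanish, or $\rho$ is conjugate to
$\phi_n\circ\rho_{\geo}$ or to its complex conjugate.
\end{theorem}

The difference of the two sides is an integral of squares. To describe it, take a
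point $z$ on the sphere at infinity, and upper half-space coordinates $(w,t)$ with
$z=\infty$. For almost every $z$, the rate of growth of vectors along rays ending
at $z$ filters $\C^n$. Refine this filtration to a complete flag. In a unitary
frame adapted to the flag, the flat connection is upper triangular, and we write
its entries above the diagonal as
\begin{equation}\label{eq.uvs}
\psi_{ij}=u_{ij}\frac{dw}t+v_{ij}\frac{d\bar w}t+s_{ij}\frac{dt}t,\qquad i<j.
\end{equation}
In Section~\ref{sub.measure} we construct a probability measure $m$ on the space
of pairs consisting of a frame of $M$ and a flag. The norms of $u_{ij}$, $v_{ij}$
and $s_{ij}$ are functions on this space.

\begin{theorem}[Proof in Section~\ref{sec.formulas}]\label{thm.formula}
Suppose that $\rho$ is irreducible, and give the flat bundle a harmonic metric of
finite energy. Then
\begin{align}
\frac{\Vol(\rho)}{\Vol(M)}&=\int\sum_{i<j}\big(|u_{ij}|^2-|v_{ij}|^2\big)\,dm,
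\label{eq.volformula}\\
\lambda_1+\dots+\lambda_k&=\frac12\int\sum_{i\le k<j}
\big(|u_{ij}|^2+|v_{ij}|^2+\tfrac12|s_{ij}|^2\big)\,dm,\qquad 0<k<n.
\label{eq.lyapformula}
\end{align}
\end{theorem}

Theorem~\ref{thm.main} gives a bound in terms of eigenvalues alone. For
$\gamma\in\Gamma$, let $\mu_1(\gamma),\dots,\mu_n(\gamma)$ be the eigenvalues of
$\rho(\gamma)$ in order of decreasing modulus, and let $\ell(\gamma)$ be the
translation length of $\gamma$ in $\H^3$. All suprema below are over loxodromic
elements.

\begin{corollary}[Proof in Section~\ref{sec.eigen}]\label{cor.eigen}
Every boundary-unipotent $\rho$ satisfies
\[
|\Vol(\rho)|\le\Vol(M)\,\sup_\gamma\frac1{\ell(\gamma)}
\sum_{i<j}\log\Big|\frac{\mu_i(\gamma)}{\mu_j(\gamma)}\Big|.
\]
\end{corollary}

If $F$ is a number field, a boundary-unipotent representation in $\SL(n,F)$ has a
class in $K_3^{\mathrm{ind}}(F)$, whose Borel regulator is the list of volumes of
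the Galois conjugates of $\rho$ \cite{GTZ}. Let $\mathrm{ht}$ be the absolute
logarithmic Weil height.

\begin{corollary}[Proof in Section~\ref{sec.eigen}]\label{cor.height}
Every boundary-unipotent $\rho\colon\Gamma\to\SL(n,F)$ satisfies
\[
\frac1{[F:\Q]}\sum_{\tau\colon F\to\C}|\Vol(\tau\circ\rho)|\le\Vol(M)\,
\sup_\gamma\frac1{\ell(\gamma)}\sum_{i\ne j}
\mathrm{ht}\Big(\frac{\mu_i(\gamma)}{\mu_j(\gamma)}\Big).
\]
\end{corollary}

The inequality persists without a hyperbolic structure if geodesics are replaced
by Brownian paths. On a closed Riemannian manifold, let $L^{\mathrm{Br}}(\rho)$ be
defined by \eqref{eq.L} using the exponents along the diffusion generated by the
Laplacian. On $\H^3$ this diffusion escapes at speed $2$, so the constant below is
also sharp.

\begin{theorem}[Proof in Section~\ref{sec.metrics}]\label{thm.ricci}
Let $M$ be a closed, oriented Riemannian $3$-manifold with $\Ric\ge-2$. Every
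representation $\rho\colon\pi_1(M)\to\PGL(n,\C)$ satisfies
$|\Vol(\rho)|\le\frac12L^{\mathrm{Br}}(\rho)\Vol(M)$.
\end{theorem}

Finally, let $G$ be a connected complex simple Lie group. Fix a positive multiple
$B$ of the Killing form, and use it in place of the trace form in
\eqref{eq.voldef}. The exponents now form a vector $\lambda$ in the positive Weyl
chamber. Let $H$ be the sum of the positive coroots.

\begin{theorem}[Proof in Section~\ref{sec.groups}]\label{thm.groups}
If $M$ is closed and hyperbolic, every $\rho\colon\Gamma\to G$ satisfies
$|\Vol(\rho)|\le B(H,\lambda)\Vol(M)$. Equality holds for a lift of $\rho_{\geo}$
followed by the principal homomorphism $\SL(2,\C)\to G$.
\end{theorem}

\subsection{Earlier work and a question}\label{sub.earlier}

The model for Theorem~\ref{thm.main} is a theorem of Eskin, Kontsevich, M\"oller
and Zorich \cite{EKMZ}. On a hyperbolic Riemann surface, they bound sums of
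Lyapunov exponents of a flat bundle from below by degrees of holomorphic
subbundles. Daniel and Deroin \cite{DD} extended this to K\"ahler manifolds. Both
results use the complex structure of the base. To our knowledge, no such bound was
known for the volume of an $\SL(n,\C)$-representation of a $3$-manifold.

Several ingredients of the proof have predecessors. Formula
\eqref{eq.lyapformula} is an analogue for harmonic metrics of the formulas of
Kontsevich \cite{Kontsevich} and Forni \cite{Forni} for the Hodge bundle.
Computing a characteristic number by averaging over a harmonic measure is the idea
of Thurston's proof of the Milnor-Wood inequality (see \cite{Calegari}), and is
close to the method of Besson, Courtois and Gallot \cite{BCG}. Reznikov
\cite{Reznikov} studied volume classes with harmonic maps, and Pitsch and Porti
\cite{PP} use a primitive of the volume class on a Borel subgroup. What is new here
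is that the volume and the exponents can be computed from the same connection
coefficients, so that they can be compared term by term.

We should say what is not proved. We obtain nothing about Neumann's conjecture on
the Bloch group, which motivated the computations in \cite{GTZ}, and we do not
determine how far the second largest volume lies below \eqref{eq.BBI}. We also do
not reprove \eqref{eq.BBI}. Its equality case is used in the last step of the
equality case of Theorem~\ref{thm.main}. Since
$L(\rho)=\sum_kk(n-k)(\lambda_k-\lambda_{k+1})$, a positive answer to the
following question would contain both inequalities.

\begin{question}
Is $|\Vol(\rho)|\le\Vol(M)\sum_{k=1}^{n-1}k(n-k)\min(1,\lambda_k-\lambda_{k+1})$?
\end{question}

\subsection{Overview of the paper}\label{sub.plan}

Section~\ref{sec.volume} treats the volume in terms of Hermitian metrics, and
contains the two local identities on which everything rests.
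Section~\ref{sec.lyap} reviews Lyapunov exponents and constructs the measure $m$.
We integrate the local identities in Section~\ref{sec.formulas}, and prove
Theorem~\ref{thm.main} in Section~\ref{sec.proof}. The corollaries are derived in
Section~\ref{sec.eigen}, and Section~\ref{sec.examples} applies the results to
representations found in \cite{GTZ}. Sections~\ref{sec.metrics} and
\ref{sec.groups} deal with other metrics and other groups.

\section{The volume of a representation}\label{sec.volume}

Until Section~\ref{sec.metrics}, $M=\Gamma\backslash\H^3$ is as in
Section~\ref{sub.results}. We allow representations in $G_n=\GL(n,\C)/U(1)$, so
that we can pass to invariant subspaces and quotients. The subgroup of $G_n$ given
by $|\det|=1$ is $\PGL(n,\C)$.

Each cusp of $M$ is a product of a torus with $[0,\infty)$, with metric
$e^{-2r}g_{\mathrm{flat}}+dr^2$. Let $M_R$ be the compact manifold obtained by
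removing the region $r>R$ from all cusps. If $M$ is closed, then $M_R=M$.

\subsection{Hermitian metrics}\label{sub.metrics}

Let $S_n$ be the space of Hermitian inner products on $\C^n$. It is a symmetric
space of non-positive curvature on which $G_n$ acts. A \emph{metric} for
$\rho\colon\Gamma\to G_n$ is a smooth equivariant map $h\colon\H^3\to S_n$. If the
columns of $g$ form a local $h$-orthonormal frame, we put
\begin{equation}\label{eq.A}
A=g^{-1}dg,\qquad \varphi=\tfrac12(A+A^*),\qquad
\omega_h=\tfrac{2i}3\Tr(\varphi\wedge\varphi\wedge\varphi).
\end{equation}
Then $dA+A\wedge A=0$. A change of frame conjugates $\varphi$ by a unitary matrix,
so $|\varphi|$ and $\omega_h$ are defined on $M$. The function $|\varphi|$ is a
constant multiple of $|dh|$. The form $\omega_h$ is the pullback of an invariant,
hence closed, form $\omega$ on $S_n$.

\begin{definition}
A metric is \emph{tame} if $|\varphi|$ is bounded, and has \emph{finite energy} if
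$|\varphi|\in L^2(M)$. A representation is \emph{tame} if it has a tame metric.
\end{definition}

Given metrics $h_0,h_1$ and a smooth function $\tau\colon M\to[0,1]$, let
$h_\tau(x)$ be the point a fraction $\tau(x)$ of the way along the geodesic from
$h_0(x)$ to $h_1(x)$. Let $\delta$ be the distance between $h_0$ and $h_1$, which
is a function on $M$. Convexity of the distance in $S_n$ gives
\begin{equation}\label{eq.convex}
|dh_\tau|\le|dh_0|+|dh_1|+\delta\,|d\tau|.
\end{equation}

\begin{lemma}\label{lem.tame}
Boundary-unipotent representations are tame.
\end{lemma}

\begin{proof}
Put a cusp at $\infty$, so that its group is a lattice $\Z^2\subset\C$ of
translations, and conjugate $\rho(\Z^2)$ into $N$. Taking logarithms, we extend
$\rho|_{\Z^2}$ to a continuous homomorphism $\nu\colon\C\to N$. For $t\ge1$,
declare the frame
\[
g=\nu(w)\diag\big(t^{(n-1)/2},t^{(n-3)/2},\dots,t^{(1-n)/2}\big)
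\]
to be orthonormal. The diagonal entries of $A$ are constant multiples of $dt/t$.
For $i<j$, the entry $A_{ij}$ is $t^{i-j}$ times a constant combination of $dw$ and
$d\bar w$, and the norm of $dw$ is a constant multiple of $t$. So $A$ is bounded.
Since $S_n$ is contractible, the metric extends from the cusps to $M$.
\end{proof}

\begin{lemma}\label{lem.additive}
Let $\rho$ be tame.
\begin{enumerate}
\item The number $\Vol(\rho)=\int_M\omega_h$ is the same for all tame metrics $h$.
\item The composition factors of $\rho$ are tame, and $\Vol(\rho)$ is the sum of
their volumes.
\item The representation $|\det\rho|^{-1/n}\rho$ in $\PGL(n,\C)$ is tame and has
the same volume as $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
For two tame metrics, $\delta=O(R)$ on $\partial M_R$. Apply Stokes' theorem to the
geodesic homotopy on $M_R\times[0,1]$. By \eqref{eq.convex}, the integral over
$\partial M_R\times[0,1]$ is $O(Re^{-2R})$. This proves (1).

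For (2), let $W$ be an invariant subspace, and choose frames whose first vectors
span $W$. Then $A=\left(\begin{smallmatrix}A'&C\\0&A''\end{smallmatrix}\right)$,
where $A'$ and $A''$ belong to the induced metrics on $W$ and $\C^n/W$. These
metrics are tame, and $|C|\le2|\varphi|$. Multiplying lengths in $W$ by
$\epsilon$, while keeping its orthogonal complement unchanged, replaces $C$ by
$\epsilon C$. Now use (1) and let $\epsilon\to0$.

For (3), rescale $h$ to have determinant $1$. This replaces $\varphi$ by its
traceless part, which does not change $\omega_h$ since
$\Tr(\varphi\wedge\varphi)=0$.
\end{proof}

\subsection{Flags}\label{sub.flags}

Let $F=(F_1\subset\dots\subset F_n)$ be a complete flag in $\C^n$. Choose a local
$h$-orthonormal frame whose first $k$ vectors span $F_k$ for every $k$. Then $A$ is
upper triangular, and we write
\[
A=a+\psi,\qquad a=\diag(a_1,\dots,a_n),\qquad b_k=\Real(a_k),
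\]
with $\psi$ strictly upper triangular. The frame is unique up to diagonal unitary
matrices. Hence $b_k$, $|\psi_{ij}|$ and the real $2$-form
\begin{equation}\label{eq.eta}
\eta=\frac i4\sum_{i<j}\psi_{ij}\wedge\overline{\psi_{ij}}
\end{equation}
depend only on $h$ and $F$. Here $|\psi_{ij}|^2$ is the sum of
$|\psi_{ij}(e)|^2$ over an orthonormal basis of tangent vectors $e$. If $\sigma_k$
is a constant non-zero vector in $F_k/F_{k-1}$, its norm in the induced metric
satisfies
\begin{equation}\label{eq.sigma}
d\log|\sigma_k|=-b_k.
\end{equation}
Flatness of $A$ gives
\begin{equation}\label{eq.structure}
d\psi_{ij}=-(a_i-a_j)\wedge\psi_{ij}-\sum_{i<k<j}\psi_{ik}\wedge\psi_{kj}.
\end{equation}

\begin{lemma}\label{lem.primitive}
For every metric and every flag, $\omega_h=-d\eta$.
\end{lemma}

\begin{proof}
Put
\[
\Theta=\sum_{i<j}(b_i-b_j)\wedge\psi_{ij}\wedge\overline{\psi_{ij}}
+i\Imag\kappa,\qquad \kappa=\Tr(\psi\wedge\psi\wedge\psi^*).
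\]
Each $\psi_{ij}\wedge\overline{\psi_{ij}}$ is purely imaginary, so
\eqref{eq.structure} gives
\[
d\sum_{i<j}\psi_{ij}\wedge\overline{\psi_{ij}}
=2i\Imag\sum_{i<j}d\psi_{ij}\wedge\overline{\psi_{ij}}=-2\Theta.
\]
Thus $d\eta=-\frac i2\Theta$. On the other hand, $\varphi=b+p$ with
$b=\diag(b_k)$ and $p=\frac12(\psi+\psi^*)$. Since $b\wedge b=0$, we have
$\Tr(\varphi^3)=3\Tr(b\wedge p\wedge p)+\Tr(p^3)$. Moreover,
\[
\Tr(b\wedge p\wedge p)=\frac14\sum_{i<j}(b_i-b_j)\wedge\psi_{ij}\wedge
\overline{\psi_{ij}},\qquad \Tr(p^3)=\frac38(\kappa-\overline\kappa),
\]
where we used $\Tr(\psi^3)=0$ and
$\Tr(\psi\wedge\psi^*\wedge\psi^*)=-\overline\kappa$. Hence
$\Tr(\varphi^3)=\frac34\Theta$ and $\omega_h=\frac i2\Theta$.
\end{proof}

A metric is \emph{harmonic} if it is a harmonic map to $S_n$. Equivalently,
$\varphi$ is coclosed for the unitary connection $d+\frac12(A-A^*)$, that is,
\begin{equation}\label{eq.harmonic}
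\dv\varphi+\sum_e\big[\tfrac12(A-A^*)(e),\varphi(e)\big]=0,
\end{equation}
the sum being over an orthonormal basis of tangent vectors.

\begin{lemma}\label{lem.div}
For every harmonic metric and every flag,
\[
\dv(b_1+\dots+b_k)=-\frac12\sum_{i\le k<j}|\psi_{ij}|^2.
\]
\end{lemma}

\begin{proof}
A commutator with a diagonal matrix has zero diagonal. So the commutator in
\eqref{eq.harmonic} has the same diagonal as
$\frac14[\psi(e)-\psi(e)^*,\psi(e)+\psi(e)^*]=\frac12[\psi(e),\psi(e)^*]$. The
first $k$ diagonal entries of $[\psi(e),\psi(e)^*]$ add up to
$\sum_{i\le k<j}|\psi_{ij}(e)|^2$.
\end{proof}

\begin{example}\label{ex.geo2}
For $\rho_{\geo}$, write $w=x+iy$ and take
$g=\left(\begin{smallmatrix}t^{1/2}&wt^{-1/2}\\0&t^{-1/2}\end{smallmatrix}\right)$.
Then $b_1=dt/2t$ and $\psi_{12}=dw/t$. So $\eta=dx\wedge dy/2t^2$, and
$\omega_h=dx\wedge dy\wedge dt/t^3$ is the hyperbolic volume form.
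Lemma~\ref{lem.div} reads $\dv b_1=-1$.
\end{example}

\subsection{Comparison with the simplicial definition}\label{sub.compare}

Bucher, Burger and Iozzi \cite{BBI} construct an invariant alternating cocycle
$B_n$ on quadruples of flags, which represents the Borel class. They show that
their invariant is the sum of the values of $B_n$ over a decorated fundamental
cycle, and that this recovers the volume of \cite{GTZ}.

\begin{proposition}\label{prop.compare}
For boundary-unipotent representations, the volume of Lemma~\ref{lem.additive}
equals the volume of \cite{GTZ,BBI}.
\end{proposition}

\begin{proof}
Let $G=\PGL(n,\C)$, and let $Q$ be the stabilizer of the standard flag. We use
rational homology of discrete groups. The form $\omega$ is $G$-invariant, and by
Lemma~\ref{lem.primitive} it has the $Q$-invariant primitive $-\eta$. So
$c\mapsto\int_c\omega+\int_{\partial c}\eta$ defines a homomorphism
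$V\colon H_3(G,Q)\to\R$. On the fundamental class of $\rho$, which lies in
$H_3(G,N)$, its value is $\int_{M_R}\omega_h+\int_{\partial M_R}\eta$ for any $h$
and $R$. Taking $h$ tame and $R\to\infty$, we see that this value is
$\Vol(\rho)$.

The cocycle $B_n$ defines a second homomorphism $V'\colon H_3(G,Q)\to\R$. The
continuous cohomology of $G$ in degree $3$ is one-dimensional. Both $\omega$ and
$B_n$ pull back under $\phi_n$ to $\binom{n+1}3$ times the hyperbolic volume class:
for $B_n$ this is in \cite{BBI}, and for $\omega$ it holds because $\phi_n$
multiplies the trace form by $\binom{n+1}3$. Hence $V=V'$ on the image of
$H_3(G)$.

It follows that the pullback of $V-V'$ to $H_3(G,N)$ factors through a subspace of
$H_2(N)$. It is invariant under conjugation by
$d=\diag(2^{n-1},2^{n-3},\dots,2^{1-n})\in Q$. The graded pieces of the lower
central series of $N$ are $\Q$-vector spaces on which $d$ acts by the scalars
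$4^k$, $k\ge1$. By the Hochschild-Serre spectral sequence, $H_2(N)$ is therefore
annihilated by a product of operators $d-4^k$ with $k\ge1$. So a $d$-invariant
functional on a $d$-invariant subspace of $H_2(N)$ vanishes.
\end{proof}

\section{Lyapunov exponents and stable flags}\label{sec.lyap}

\subsection{The exponents}\label{sub.exponents}

Let $h$ be a tame metric for $\rho\colon\Gamma\to G_n$. For a geodesic $x(T)$,
consider the identity map from $(\C^n,h(x(0)))$ to $(\C^n,h(x(T)))$. The logarithms
of its singular values are $O(T)$. The geodesic flow of $M$ is ergodic for the
Liouville measure, so by Oseledets' theorem \cite{Oseledets} these logarithms,
divided by $T$, converge almost everywhere and in mean to constants
$\lambda_1\ge\dots\ge\lambda_n$. Reversing geodesic segments preserves the
Liouville measure and inverts the map, so
\begin{equation}\label{eq.symmetry}
\lambda_k=-\lambda_{n+1-k}.
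\end{equation}
When $x(T)$ is near $\gamma o$, the singular values are comparable to those of
$\rho(\gamma)^{-1}$. Hence the $\lambda_k$ do not depend on $h$, and by
\eqref{eq.symmetry} they are the exponents of Definition~\ref{def.lyap}.

The exponents of a reducible representation are those of its composition factors,
counted with multiplicity \cite{Key}. By \eqref{eq.symmetry} they add up to zero.
In particular the rescaling in Lemma~\ref{lem.additive}(3) does not change them,
and
\begin{equation}\label{eq.Lsum}
L(\rho)=2\sum_{k=1}^{n-1}(\lambda_1+\dots+\lambda_k).
\end{equation}

Oseledets' theorem also provides, for almost every ray, the filtration of $\C^n$ by
the subspaces
\[
\Big\{\xi\ \Big|\ \limsup_{T\to\infty}\tfrac1T\log|\xi|_{h(x(T))}\le c\Big\},
\qquad c\in\R.
\]
We call a complete flag \emph{stable} if it refines this filtration. For a stable
flag, Oseledets' theorem and \eqref{eq.symmetry} give
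\begin{equation}\label{eq.stable}
\lim_{T\to\infty}\tfrac1T\log|\sigma_k|_{h(x(T))}=\lambda_{n+1-k}=-\lambda_k.
\end{equation}
Two rays with the same end point $z$ stay a bounded distance apart, and $h$ is
tame. So the filtration and the validity of \eqref{eq.stable} depend only on $z$.
Let $\Fl$ be the flag variety. For almost every $z\in\partial\H^3$ we obtain a
non-empty closed set $\Fl_z\subset\Fl$ of stable flags, which depends measurably
and equivariantly on $z$.

\subsection{The measure}\label{sub.measure}

The action of $\Gamma$ on $\partial\H^3$ with Lebesgue measure is amenable
\cite{Zimmer}. Hence there is a measurable equivariant family of probability
measures $\nu_z$ on $\Fl_z$. (If the exponents are distinct, $\Fl_z$ is a point and
there is no choice.) Let
\[
\FF=\Gamma\backslash\big(\PSL(2,\C)\times\Fl\big),
\]
and let $m$ be the probability measure on $\FF$ given by Haar measure in
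$g\in\PSL(2,\C)$ and by $\nu_{g\infty}$ in the flag. The map $\FF\to M$ has compact
fibers and takes $m$ to the normalized volume.

The matrices of Example~\ref{ex.geo2} form a subgroup $P\subset\PSL(2,\C)$. It
acts on $\FF$ by right multiplication on $g$. This action preserves Haar measure
and the point $g\infty$, so \emph{it preserves $m$}. Each orbit is parametrized by
$\H^3$, with a constant flag and with coordinates $(w,t)$ in which $g\infty$ is at
infinity. The action is generated by the vector fields
\begin{equation}\label{eq.fields}
Y_1=t\partial_x,\quad Y_2=t\partial_y,\quad X=t\partial_t,\qquad
[X,Y_j]=Y_j,\quad [Y_1,Y_2]=0.
\end{equation}
They form a positive orthonormal frame along the orbits, and $X$ generates the
geodesic flow towards $g\infty$.

For any metric $h$, the forms $b_k$ and $\eta$ of Section~\ref{sub.flags} are
smooth forms along the orbits. The norms of the coefficients in \eqref{eq.uvs} are
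continuous functions on $\FF$, and
\begin{equation}\label{eq.coeffs}
\eta(Y_1,Y_2)=\frac12\sum_{i<j}\big(|u_{ij}|^2-|v_{ij}|^2\big),\qquad
|\psi_{ij}|^2=2|u_{ij}|^2+2|v_{ij}|^2+|s_{ij}|^2.
\end{equation}

\section{The integral formulas}\label{sec.formulas}

The measure $m$ is invariant under $P$, but $P$ is not unimodular. As a result,
exact forms along the orbits need not integrate to zero.

\begin{lemma}\label{lem.stokes}
Let $\beta$ be a smooth $1$-form and $\theta$ a smooth $2$-form along the orbits
of $P$. If $\beta$, $\dv\beta$, $\theta$ and $d\theta$ are $m$-integrable, then
\[
\int\dv\beta\,dm=-2\int\beta(X)\,dm,\qquad
\int d\theta(Y_1,Y_2,X)\,dm=-2\int\theta(Y_1,Y_2)\,dm.
\]
\end{lemma}

\begin{proof}
By \eqref{eq.fields},
\begin{align*}
\dv\beta&=Y_1\beta(Y_1)+Y_2\beta(Y_2)+X\beta(X)-2\beta(X),\\
d\theta(Y_1,Y_2,X)&=Y_1\theta(Y_2,X)-Y_2\theta(Y_1,X)+X\theta(Y_1,Y_2)
-2\theta(Y_1,Y_2).
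\end{align*}
The three vector fields preserve $m$. So the derivative terms integrate to zero
when the forms have compact support. In general, multiply the forms by functions
on $M$ which equal $1$ on $M_R$, vanish outside $M_{R+1}$ and have uniformly
bounded gradient, and let $R\to\infty$.
\end{proof}

\begin{proposition}\label{prop.anymetric}
Let $\rho$ be tame and let $h$ be a metric of finite energy. Then
\eqref{eq.volformula} holds, and $\int b_k(X)\,dm=\lambda_k$ for every $k$.
\end{proposition}

\begin{proof}
Suppose first that $h$ is tame, so that $\omega_h$, $\eta$ and $b_k$ are bounded.
Lemmas~\ref{lem.primitive} and \ref{lem.stokes} give
\[
\frac{\Vol(\rho)}{\Vol(M)}=\int\omega_h(Y_1,Y_2,X)\,dm=2\int\eta(Y_1,Y_2)\,dm,
\]
which is \eqref{eq.volformula} by \eqref{eq.coeffs}. By \eqref{eq.sigma} and
\eqref{eq.stable}, the time averages of $b_k(X)$ along the flow of $X$ tend to
$\lambda_k$ at $m$-almost every point. Since the flow preserves $m$, the integral
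of $b_k(X)$ is $\lambda_k$.

Now let $h$ have finite energy, let $h_1$ be tame, and let $\delta$ be the distance
between them. Then $\delta$ is locally Lipschitz and $|d\delta|\in L^2(M)$. Along a
ray in a cusp, $(\delta^2e^{-2r})'\le(\delta'^2-\delta^2)e^{-2r}$, and therefore
\[
\int_0^\infty\delta^2e^{-2r}\,dr\le\delta(0)^2+\int_0^\infty\delta'^2e^{-2r}\,dr.
\]
Hence $\delta\in L^2(M)$. Interpolate from $h$ on $M_R$ to $h_1$ outside
$M_{R+1}$, using functions $\tau$ with uniformly bounded gradient. This gives tame
metrics $h_R$ which agree with $h$ on $M_R$. By \eqref{eq.convex}, the energy of
$h_R$ outside $M_R$ tends to zero. The two integrands are bounded by constant
multiples of $|\varphi|^2$ and $|\varphi|$. So the two formulas for $h$ are limits
of those for $h_R$.
\end{proof}

We need the following existence theorem. It is due to Donaldson \cite{Donaldson}
and Corlette \cite{Corlette88} for closed manifolds, and to Corlette
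\cite{Corlette92} in the non-compact case; see also \cite{KS}. The hypothesis says
that the image fixes no point at infinity of the symmetric space of $\PGL(n,\C)$.

\begin{theorem}\label{thm.corlette}
If an irreducible representation $\Gamma\to\PGL(n,\C)$ has a metric of finite
energy, then it has a harmonic metric of finite energy.\qed
\end{theorem}

\subsection{Proof of Theorem~\ref{thm.formula}}

We prove it for all tame irreducible representations in $\PGL(n,\C)$. A harmonic
metric of finite energy exists by Theorem~\ref{thm.corlette}, and
\eqref{eq.volformula} is part of Proposition~\ref{prop.anymetric}. Let
$\beta=b_1+\dots+b_k$. Both $\beta$ and, by Lemma~\ref{lem.div}, $\dv\beta$ are
integrable. Proposition~\ref{prop.anymetric} and Lemmas~\ref{lem.stokes} and
\ref{lem.div} give
\[
\lambda_1+\dots+\lambda_k=\int\beta(X)\,dm=-\frac12\int\dv\beta\,dm
=\frac14\int\sum_{i\le k<j}|\psi_{ij}|^2\,dm.
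\]
By \eqref{eq.coeffs}, this is \eqref{eq.lyapformula}.\qed

\section{Proof of Theorem~\ref{thm.main}}\label{sec.proof}

\subsection{The inequality}

Let $\rho$ be tame and irreducible. By Lemma~\ref{lem.additive}(3), we may assume
that it takes values in $\PGL(n,\C)$. Add the formulas \eqref{eq.lyapformula} for
$0<k<n$. The entry $(i,j)$ occurs for $j-i$ values of $k$. Using \eqref{eq.Lsum}
and \eqref{eq.volformula}, we obtain
\begin{equation}\label{eq.defect}
L(\rho)-\frac{\Vol(\rho)}{\Vol(M)}=\int\sum_{i<j}\Big((j-i-1)|u_{ij}|^2
+(j-i+1)|v_{ij}|^2+\frac{j-i}2|s_{ij}|^2\Big)\,dm\ \ge\ 0.
\end{equation}
Complex conjugation of $\rho$ preserves the exponents and changes the sign of the
volume. So \eqref{eq.main} holds for $\rho$.

If $\rho$ is boundary-unipotent, with composition factors $\rho_r$, then
Lemmas~\ref{lem.tame} and \ref{lem.additive} give
\begin{equation}\label{eq.factors}
|\Vol(\rho)|\le\sum_r|\Vol(\rho_r)|\le\Vol(M)\sum_rL(\rho_r)\le\Vol(M)L(\rho).
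\end{equation}
The last step holds because $L(\rho)-\sum_rL(\rho_r)$ is the sum of
$|\lambda_i-\lambda_j|$ over the pairs of exponents that belong to different
factors.

\subsection{The case of equality}

Equality holds in the cases listed in the theorem. Conversely, suppose that it
holds and that $L(\rho)>0$. If $\rho$ had more than one composition factor,
equality in \eqref{eq.factors} would make all exponents equal. So $\rho$ is
irreducible. After complex conjugation, we may assume that $\Vol(\rho)>0$.

By \eqref{eq.defect}, all $v_{ij}$ and $s_{ij}$, and all $u_{ij}$ with $j>i+1$,
vanish $m$-almost everywhere. By continuity they vanish on the support of $m$,
which is a union of $P$-orbits. Fix $0<k<n$ and write $u=u_{k,k+1}$. The exponents
are decreasing, have sum zero and are not all zero, so
$\lambda_1+\dots+\lambda_k>0$. By \eqref{eq.lyapformula}, $u$ is non-zero on a set
of positive measure.

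For the entry $(k,k+1)$, equation \eqref{eq.structure} has no quadratic term.
Evaluate it on $(X,Y_1)$ along an orbit in the support of $m$. There
$\psi_{k,k+1}(X)=0$ and $\psi_{k,k+1}(Y_1)=u$, and we find
\[
Xu-u=-(a_k-a_{k+1})(X)\,u.
\]
Together with \eqref{eq.sigma}, this shows that
\begin{equation}\label{eq.conserved}
e^{-T}\,|u|\,\frac{|\sigma_{k+1}|}{|\sigma_k|}
\end{equation}
is constant in the time $T$ along each flow line of $X$ in the support.

Choose a compact set $K\subset\FF$ of positive measure on which $|u|$ is bounded
below by a positive number. By Poincar\'e recurrence, almost every point of $K$
returns to $K$ at arbitrarily large times. Over $K$ the harmonic metric is
comparable to a tame metric, so \eqref{eq.stable} holds for it along the return
times. Taking logarithms in \eqref{eq.conserved} and dividing by $T$ gives
$\lambda_k-\lambda_{k+1}=1$.

This holds for every $k$. Hence $L(\rho)=\binom{n+1}3$ and
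$\Vol(\rho)=\binom{n+1}3\Vol(M)$. By Proposition~\ref{prop.compare} and the
equality case of \eqref{eq.BBI}, $\rho$ is conjugate to
$\phi_n\circ\rho_{\geo}$.\qed

\section{Eigenvalues of closed geodesics}\label{sec.eigen}

Write $\ell_\rho(\gamma)=\sum_{i<j}\log|\mu_i(\gamma)/\mu_j(\gamma)|$. We use the
following theorem of Abels, Margulis and Soifer \cite{AMS} and Benoist
\cite{Benoist}, in the form stated in \cite{GGKW}. For a semisimple representation
of $\Gamma$ in a real reductive group, there are a finite set $\Phi\subset\Gamma$
and a constant $C$ with this property: for each $\gamma\in\Gamma$ there is
$f\in\Phi$ such that the Jordan projection of the image of $\gamma f$ is within $C$
of the Cartan projection of the image of $\gamma$. For a product of groups
$\PGL(n,\C)$, these projections list the logarithms of the moduli of the
eigenvalues and of the singular values in each factor.

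\begin{lemma}\label{lem.periodic}
If $\rho_1,\dots,\rho_q$ are boundary-unipotent, then
\[
\sum_rL(\rho_r)\le\sup_\gamma\frac1{\ell(\gamma)}\sum_r\ell_{\rho_r}(\gamma).
\]
\end{lemma}

\begin{proof}
Neither side changes if each $\rho_r$ is replaced by its semisimplification. Let
$L$ denote the left side, which we may assume to be positive. Take a ray which is
typical for all the $\rho_r$, with $\gamma_k$ and $T_k$ as in
Definition~\ref{def.lyap}. Apply the theorem above to the product representation.
We get $f_k\in\Phi$ with
\[
\sum_r\ell_{\rho_r}(\gamma_kf_k)=LT_k+o(T_k),\qquad
\ell(\gamma_kf_k)\le d(o,\gamma_kf_ko)=T_k+O(1).
\]
For large $k$ the first quantity is positive. So $\gamma_kf_k$ is neither trivial
nor parabolic, and the lemma follows.
\end{proof}

Corollary~\ref{cor.eigen} follows from Theorem~\ref{thm.main} and the case $q=1$.
For Corollary~\ref{cor.height}, apply Theorem~\ref{thm.main} and
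Lemma~\ref{lem.periodic} to the representations $\tau\circ\rho$. The ratios
$\mu_i(\gamma)/\mu_j(\gamma)$, $i\ne j$, are the roots of a polynomial over $F$, and
$\sum_\tau\ell_{\tau\circ\rho}(\gamma)$ is $[F:\Q]$ times the archimedean part of
the sum of their heights. The non-archimedean part is non-negative, which finishes
the proof.

\section{Examples}\label{sec.examples}

The numerical volumes below are taken from \cite{GTZ}.

\begin{example}[The $5_2$ knot complement]
Here $\Vol(M)=2.8281\ldots$. One component of the Ptolemy variety for $n=3$
contains a representation of volume $6.3326\ldots$, which is not a Galois conjugate
of $\phi_3\circ\rho_{\geo}$. By \eqref{eq.symmetry} its exponents are
$\lambda_1,0,-\lambda_1$, so $L=4\lambda_1$. Theorem~\ref{thm.main} gives
$\lambda_1>0.559$. For comparison, $\phi_3\circ\rho_{\geo}$ has $\lambda_1=1$.
\end{example}

\begin{example}[The figure $8$ knot complement]
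Here $\Vol(M)=2.0298\ldots$, and for $n=4$ there is a boundary-unipotent
representation of volume $8.3555\ldots$. Theorem~\ref{thm.main} gives
$6\lambda_1+2\lambda_2>4.116$, and in particular $\lambda_1>0.514$. By
Corollary~\ref{cor.eigen}, some closed geodesic has
$\ell_\rho(\gamma)>4.116\,\ell(\gamma)$.
\end{example}

\begin{example}[Maps of non-zero degree]
Let $f\colon M\to M'$ be a map between closed, oriented $3$-manifolds, where $M$
has $\Ric\ge-2$ and $M'$ is hyperbolic. Let $c$ be the speed at which the image
under $f$ of the diffusion on $M$ escapes to infinity in $\H^3$. The holonomy of
$M'$ pulls back to a representation with volume $\deg(f)\Vol(M')$ and with
$L^{\mathrm{Br}}=c$. Theorem~\ref{thm.ricci} gives
$|\deg(f)|\Vol(M')\le\frac c2\Vol(M)$, with equality for Riemannian coverings.
\end{example}

\section{Other metrics}\label{sec.metrics}

We prove Theorem~\ref{thm.ricci}. Since $M$ is closed, all Hermitian metrics are
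tame. Lemmas~\ref{lem.additive}, \ref{lem.primitive} and \ref{lem.div} hold with
$\H^3$ replaced by the universal cover $\widetilde M$. Let $Z_T$ be the diffusion
on $\widetilde M$ generated by $\Delta=\dv\circ\,d$, with starting point
distributed by volume. By definition, the sum of the first $k$ Brownian exponents
is
\[
\Lambda_k=\lim_{T\to\infty}\frac1T\,\mathbb E\log
\big\|\textstyle\bigwedge^k\mathrm{id}\colon h(Z_0)\to h(Z_T)\big\|.
\]
As in \eqref{eq.Lsum}, $L^{\mathrm{Br}}(\rho)=2\sum_{0<k<n}\Lambda_k$.

Passing to the semisimplification preserves the volume. It does not increase
$\Lambda_k$, because it replaces each $\bigwedge^k\rho(\gamma)$ by its diagonal
blocks in a fixed decomposition. So we may assume that $\rho$ is semisimple, and
then it has a harmonic metric \cite{Corlette88}.

Let $\FF=\widetilde M\times_\rho\Fl$. This is a compact manifold, foliated by
leaves which cover $M$. By Garnett \cite{Garnett}, it carries a probability measure
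$m$ which is invariant under the leafwise diffusion. Locally, $m$ disintegrates
into leafwise volume times a positive function $q$, which is harmonic and extends
to a positive harmonic function on the universal cover of the leaf. The projection
of $m$ to $M$ is invariant under the diffusion, so it is the normalized volume. The
leafwise form $\alpha=d\log q$ is well defined almost everywhere. The sharp form of
Yau's gradient estimate \cite{LW} says that $|\alpha|\le2$, since $\Ric\ge-2$ and
the leaves are complete of dimension $3$.

Let $*$ be the leafwise Hodge star. Integration by parts in foliation charts and
Lemma~\ref{lem.primitive} give
\[
\frac{\Vol(\rho)}{\Vol(M)}=-\int *\,d\eta\,dm=\int *(\alpha\wedge\eta)\,dm.
\]
Since $i\,\psi_{ij}\wedge\overline{\psi_{ij}}
=2\Real\psi_{ij}\wedge\Imag\psi_{ij}$ has norm at most $|\psi_{ij}|^2$, we get
\begin{equation}\label{eq.ricci1}
\frac{|\Vol(\rho)|}{\Vol(M)}\le\frac12\int\sum_{i<j}|\psi_{ij}|^2\,dm.
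\end{equation}

On $\widetilde M\times\{F\}$, let $f_k$ be the logarithm of the norm of a constant
generator of $\bigwedge^kF_k$. It has bounded gradient. By \eqref{eq.sigma} and
Lemma~\ref{lem.div}, $\Delta f_k=\frac12\sum_{i\le k<j}|\psi_{ij}|^2$. Start the
leafwise diffusion with distribution $m$. Dynkin's formula and the invariance of
$m$ give
\[
\mathbb E\big(f_k(Z_T)-f_k(Z_0)\big)=T\int\Delta f_k\,dm.
\]
The increment of $f_k$ is at most the logarithm of the norm which defines
$\Lambda_k$. Hence $\frac12\int\sum_{i\le k<j}|\psi_{ij}|^2\,dm\le\Lambda_k$.
Summing over $k$ bounds the right side of \eqref{eq.ricci1} by
$\sum_k\Lambda_k=\frac12L^{\mathrm{Br}}(\rho)$.\qed

\section{Other groups}\label{sec.groups}

We prove Theorem~\ref{thm.groups}. Fix a maximal compact subgroup $K\subset G$, and
let $\xi\mapsto\xi^*$ be the conjugate-linear involution of the Lie algebra which
is $-1$ on that of $K$. A metric is now an equivariant map to $G/K$. We define $A$
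and $\varphi$ as in \eqref{eq.A}, and put
$\omega_h=\frac i3B(\varphi\wedge[\varphi,\varphi])$. The vector $\lambda$ is the
limit of the Cartan projections of $\rho(\gamma_k)$, divided by $T_k$.

The functional $B(H,\cdot)$ takes positive and commensurable values on the simple
coroots. So some positive multiple $cB(H,\cdot)$ is the highest weight of an
irreducible representation $V$ of $G$. The top Lyapunov exponent of $\rho$ on $V$
is $cB(H,\lambda)$.

The semisimplification of $\rho$ is a limit of conjugates of $\rho$, so it has the
same volume. As in Section~\ref{sec.metrics}, its top exponent on $V$ is no larger.
We may thus assume that $\rho$ is semisimple and choose a harmonic metric
\cite{Corlette88}. Let $\Fl$ be the variety of Borel subgroups. Amenability gives
an equivariant family of probability measures $\nu_z$ on $\Fl$, and we define $m$
as in Section~\ref{sub.measure}.

In a frame adapted to a point of $\Fl$, we have
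$A=a+\sum_{\alpha>0}\psi_\alpha$, with $a$ in the Cartan subalgebra and
$\psi_\alpha$ in the root space of $\alpha$. Let $b=\frac12(a+a^*)$, and measure
norms by $|\xi|^2=B(\xi,\xi^*)$. The trace form of $V$ is a positive multiple of
$B$. So Lemma~\ref{lem.primitive}, applied in an orthonormal basis of weight
vectors of $V$, and Lemma~\ref{lem.stokes} give
\[
\frac{\Vol(\rho)}{\Vol(M)}=\int\sum_{\alpha>0}\big(|u_\alpha|^2-|v_\alpha|^2\big)
\,dm,\qquad\text{hence}\qquad
\frac{|\Vol(\rho)|}{\Vol(M)}\le\frac12\int\sum_{\alpha>0}|\psi_\alpha|^2\,dm.
\]
Pairing \eqref{eq.harmonic} with $H$ gives
$\dv B(H,b)=-\frac12\sum_{\alpha>0}\alpha(H)|\psi_\alpha|^2$. Since
$\alpha(H)\ge2$ for every positive root, Lemma~\ref{lem.stokes} yields
\[
\int B(H,b(X))\,dm=\frac14\int\sum_{\alpha>0}\alpha(H)|\psi_\alpha|^2\,dm
\ge\frac{|\Vol(\rho)|}{\Vol(M)}.
\]
A constant highest weight vector $\sigma\in V$ for the given Borel subgroup
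satisfies $d\log|\sigma|=-cB(H,b)$. So $c$ times the left side is the mean growth
rate of $\sigma$ along the flow of $-X$. This is at most the top exponent
$cB(H,\lambda)$, which proves the inequality.

The principal homomorphism sends $\diag(1,-1)$ to $H$, so it pulls $B$ back to
$\frac12B(H,H)$ times the trace form. For its composition with a lift of
$\rho_{\geo}$, we therefore have $\Vol(\rho)=\frac12B(H,H)\Vol(M)$ and
$\lambda=\frac12H$, and equality holds.\qed

\end{document}
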